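\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\stmt}[1]{\vspace{0.2in}\noindent{\bf #1.}}

\title{\bf Germs of foliations with no topological polynomial model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask whether every germ of analytic vector field is topologically equivalent to a polynomial one. We show that the answer is negative for holomorphic germs in $\C^2$ and for real analytic germs in $\R^d$, $d\ge 4$. For nondegenerate singularities in $\C^2$, counterexamples exist exactly when the ratio of the eigenvalues is a negative irrational number which is not a Brjuno number.
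\end{abstract}

\section{\bf Introduction}

The question studied here is the following. Consider germs of analytic vector fields, real or complex, which vanish at the origin. Two of them are {\bf topologically equivalent} when a germ of homeomorphism fixing the origin carries the zeros and the trajectories of one onto those of the other. In the complex case the trajectories are the leaves of a holomorphic foliation. Does every equivalence class contain a polynomial vector field?

We allow more generally {\bf algebraic} germs, whose components are power series algebraic over the ring of polynomials. In suitable local coordinates, every singularity of an algebraic foliation on a smooth surface is generated by such a germ.

The first examples suggest a positive answer. Take a germ in $(\C^2,0)$ with invertible linear part, and let $\lambda$ be the ratio of its eigenvalues. If $\lambda$ is not a negative real number, the Poincar\'e--Dulac theorem provides a polynomial normal form. If $\lambda$ is a negative Brjuno number, the germ is linearizable (\cite{B}). If $\lambda$ is a negative rational number, Camacho and Sad (\cite{CS}) found polynomial models for all the topological classes. Isolated singularities in $(\R^2,0)$ have polynomial models as well: they are centers or foci (\cite{E}, \cite{I}), or else are topologically determined by a finite jet (\cite{D}). The corresponding statements for germs of analytic sets and of analytic functions are true in every dimension (\cite{M}, \cite{BPR}).

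Negative results are known for {\it holomorphic} equivalence. Genzmer and Teyssier (\cite{GT}) obtained them for saddle-nodes, Teyssier (\cite{T}) for resonant saddles, and Calsamiglia and Sad (\cite{CaS}) for foliations that one blow-up makes regular. An explicit example is given in \cite{R}. The proof in \cite{CaS}, which builds on \cite{GT}, has three parts. An invariant with values in an infinite dimensional space is attached to the foliation. Its values are realized by a gluing. Finally, the polynomial equations are shown to fill only countably many finite dimensional pieces of that space.

The invariants used in these papers are not preserved by homeomorphisms, as the resonant saddles show, and we know of no earlier counterexample to the topological question (see \cite{MMS} for a survey of the topological classification). We carry out the same three steps with a topological invariant.

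\stmt{Theorem 1} Let $\alpha>0$ be an irrational number which is not a Brjuno number. There are uncountably many germs of holomorphic vector fields in $(\C^2,0)$ with linear part $x\,\partial_x-\alpha y\,\partial_y$ which are pairwise topologically inequivalent, and none of which is topologically equivalent to an algebraic germ.

\vspace{0.2in}
The invariant is a sequence of rotation numbers, carried by loops in the leaves which can be taken as close to the singularity as we wish. Together with the results recalled above, Theorem 1 gives a complete answer in terms of the eigenvalues.

\stmt{Theorem 2} Let $\lambda\in\C^*$. The germs in $(\C^2,0)$ with invertible linear part and ratio of eigenvalues $\lambda$ are all topologically equivalent to polynomial ones if and only if $\lambda$ is not a negative irrational non-Brjuno number. If $\lambda$ is negative and irrational, their foliations are all holomorphically equivalent to polynomial ones if and only if $\lambda$ is a Brjuno number.

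\vspace{0.2in}
The last assertion is a by-product. It settles the case of irrational saddles, which the introduction of \cite{CaS} records as unknown. The same construction also answers the real question.

\stmt{Theorem 3} For every $d\ge4$ there is a germ of real analytic vector field in $(\R^d,0)$ which is not topologically equivalent to any algebraic germ. For even $d$ its linear part can be taken invertible.

\vspace{0.2in}
We do not know what happens in $(\R^3,0)$.

The invariant is introduced in Section 2 and realized in Sections 3 and 4. Theorems 1 and 2 are proved in Section 5, and Theorem 3 in Section 6.

\section{\bf Preliminaries}

Write $\|\cdot\|$ for the distance to the nearest integer. To an irrational number $\alpha$ we associate
$$
\alpha_0=\|\alpha\|,\qquad \alpha_{j+1}=\|1/\alpha_j\|,\qquad \beta_0=1,\qquad \beta_{j+1}=\beta_j\alpha_j .
$$
Thus $0<\alpha_j<1/2$ and $\sum\beta_j\le 2$. By \cite{Y}, $\alpha$ fails to be a Brjuno number exactly when
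\begin{equation}\label{brjuno}
\sum_{j\ge0}\beta_j\log(1/\alpha_j)=+\infty .
\end{equation}

Let $\mathcal F$ be a regular real analytic foliation, of real codimension $m\ge2$, on an open subset of a Euclidean space. For $\zeta\in S^1$ put
$$
R_\zeta(a,v)=(a,\zeta v),\qquad (a,v)\in\R^{m-2}\times\C .
$$
We define $\Rot(\mathcal F)$ as the set of $\zeta\in S^1$, other than roots of unity, such that the holonomy of some loop in a leaf of $\mathcal F$ is topologically conjugate to the germ of $R_\zeta$ at $0$. This set is stable under $\zeta\mapsto\zeta^{-1}$, and it can only decrease when $\mathcal F$ is restricted to a smaller open set. A homeomorphism sending leaves onto leaves conjugates the holonomies of corresponding loops, so it preserves $\Rot(\mathcal F)$.

For a vector field $V$ and an open set $U$, we write $\Rot(V,U)$ for the invariant of the foliation defined by $V$ on $U\setminus\{V=0\}$.

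The next lemma recovers $\zeta$ from a derivative. It is an elementary variant, with a manifold of fixed points, of the theorem of Naishul (\cite{N}; see also \cite{GLP}).

\stmt{Lemma 1} Let $P$ be a germ of real analytic diffeomorphism of $(\R^m,0)$ which is topologically conjugate to $R_\zeta$, where $\zeta$ is not a root of unity. Then every neighborhood of $0$ contains a nonempty relatively open subset of $\Fix(P)$ at each point of which $DP$ has an eigenvalue in $\R_{>0}\,\zeta$.

\proof Write $\zeta=e^{2\pi i\theta}$ and $H\circ R_\zeta=P\circ H$. The set $\Fix(P)$ is analytic and is a topological manifold of dimension $m-2$. On a dense open subset it is therefore an analytic submanifold of that dimension. Let $p=H(a_0,0)$ belong to this subset, and let $v$ be an analytic submersion to $\C$, defined near $p$, such that $\Fix(P)=\{v=0\}$. Near $p$ we have
$$
v\circ P=Bv+o(|v|),
$$
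where $B$ is the real linear automorphism of $\C$ induced by $DP(p)$. Let $b$ be the homeomorphism of $\R/\mathbb Z$ given by the action of $B$ on half-lines.

For small $r>0$ the loop $\gamma(x)=H(a_0,re^{2\pi ix})$ satisfies $P(\gamma(x))=\gamma(x+\theta)$. It generates the fundamental group of $H(N)\setminus\Fix(P)$, where $N$ is a small product neighborhood of $(a_0,0)$. This set contains loops along which $v$ winds once, so the winding number $w$ of $v\circ\gamma$ is $\pm1$.

Let $2\pi\phi(x)$ be a continuous argument of $v(\gamma(x))$. Given a small $\delta>0$, if $r$ is small enough then $\phi(x+\theta)$ is $\delta$-close to $b(\phi(x))$ modulo $1$. Hence $b$ has degree one, and one of its lifts $\tilde b$ satisfies
$$
|\phi(x+\theta)-\tilde b(\phi(x))|\le\delta\qquad (x\in\R).
$$
As $\tilde b$ is increasing, $\phi(j\theta)$ lies between the $j$-th iterates of $\phi(0)$ under $\tilde b-\delta$ and $\tilde b+\delta$. Since $\phi(j\theta)/j\to w\theta$, the number $w\theta$ lies between the translation numbers of these two maps. Letting $\delta\to0$, we find that $b$ has rotation number $\pm\theta$, which is irrational. So $B$ has no real eigenvalue, and its eigenvalues are $\rho\zeta$ and $\rho\zeta^{-1}$ with $\rho>0$. They are eigenvalues of $DP(p)$. \qed

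\section{\bf A Model}

Starting from a map with multiplier $e^{2\pi i/\alpha}$ at the origin, we build a map with multiplier $e^{2\pi i\alpha}$ which inherits its cycles and has one new fixed point. This inverse renormalization is due to Yoccoz (\cite{Y}) and was developed by P\'erez-Marco (\cite{PM}). We need to prescribe the multiplier of the new fixed point, so we give the construction in full. The facts used on quasiconformal maps can be found in \cite{LV}.

Let $\D_r=\{|z|<r\}$, $\D=\D_1$ and $\eta=10^{-3}$. We denote by $\mathcal S(\alpha)$ the set of maps
$$
f(z)=e^{2\pi i\alpha}\,z\,e^{2\pi i\varphi(z)},\qquad \varphi\ \text{holomorphic on}\ \D,\quad\varphi(0)=0,\quad|\varphi'|\le\eta .
$$
It is compact for locally uniform convergence, and conjugation by $z\mapsto\bar z$ exchanges $\mathcal S(\alpha)$ and $\mathcal S(-\alpha)$. By Koebe's distortion theorem there is an absolute constant $r_0\in(0,1)$ with the following property: if $f(z)=e^{2\pi i\alpha}z+\cdots$ is univalent on $\D_r$, then $f(r_0rz)/(r_0r)$ belongs to $\mathcal S(\alpha)$. A {\it cycle} will always mean a periodic orbit contained in $\D\setminus\{0\}$.

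\stmt{Lemma 2} There is an absolute constant $C\ge1$ such that, given $0<\alpha<1/2$, $g\in\mathcal S(1/\alpha)$ and $s\in[0,\eta]$, some $f\in\mathcal S(\alpha)$ has the following properties.
\begin{itemize}
\item[(a)] If $C\alpha<1$, then $f$ has a fixed point in $\overline\D_{C\alpha}\setminus\{0\}$ with multiplier $\exp(-2\pi i/(\alpha^{-1}+s))$.
\item[(b)] Suppose that $g$ has a cycle of period $q$ and multiplier $\mu$ in $\{|z|\le e^{-h}\}$, where $\alpha h\ge10$ and $r:=C\alpha e^{-\alpha h}<1$. Then $f$ has a cycle in $\overline\D_r$ with multiplier $1/\mu$ and period at most $2q/\alpha$.
\end{itemize}

\proof Put $A=1/\alpha>2$, and let $\varphi$ be the function which defines $g$.

\medskip
\noindent{\bf Step 1: gluing.} Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1,\infty)$, with $|\chi'|\le2$. For $Z=x+iy$ define
$$
E(Z)=\chi(y)\,\varphi(e^{2\pi iZ})+(1-\chi(y))\,s,\qquad G(Z)=Z+A+E(Z).
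$$
We have $|E|\le\eta$ and $|DE|\le11\eta$. So $G$ is a diffeomorphism of $\C$, and it commutes with $T(Z)=Z+1$. On $\{y>1\}$ it is a holomorphic lift of $g$, and on $\{y<0\}$ it is the translation by $A+s$.

The closed region $\Omega$ between $i\R$ and $G(i\R)$ is a fundamental domain for $G$. The map
$$
\Psi(x+iy)=x+iy+\max(0,x-A+1)\,E(iy)
$$
differs from the identity by a $12\eta$-Lipschitz map on the strip $0\le x\le A$. It sends this strip homeomorphically onto $\Omega$, and $\Psi(A+iy)=G(\Psi(iy))$. Hence $\Psi^{-1}$ extends to a covering $\Pi:\C\to\C/A\mathbb Z$ whose fibers are the orbits of $G$. We define a quasiconformal homeomorphism $F$ of the cylinder $\C/A\mathbb Z$ by
$$
F\circ\Pi=\Pi\circ T .
$$
Since $E\to0$ as $y\to+\infty$, we have $F(Z)=Z+1+o(1)$ at the upper end.

Let $\nu$ be the Beltrami coefficient of $\Psi$, regarded on the cylinder, and let $Q$ be the image in the cylinder of the square $|x|\le2$, $|y|\le2$. We claim that $F$ preserves $\nu$ outside $Q$. Indeed, read in $\Omega$, the map $F$ is $T$ at the points $Z$ with $Z+1\in\Omega$, and $G^{-1}\circ T$ at the others. In the second case $\re\Psi^{-1}(Z)\in[A-2,A]$. If moreover $\Pi(Z)\notin Q$, then $|\im G^{-1}(Z+1)|>1$, so $G^{-1}\circ T$ is holomorphic near $Z$. This proves the claim. Note also that $F^{-1}(0)=\Pi(-1)\in Q$.

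\medskip
\noindent{\bf Step 2: uniformization.} Let $c=6\pi e^{2\pi}$. The coordinate
$$
z=\frac{c\,\alpha}{1-e^{-2\pi i\alpha Z}}
$$
identifies the cylinder with the Riemann sphere minus two points. The upper end becomes $z=0$, the lower end becomes $z=c\alpha$, and $Z=0$ becomes $z=\infty$. On the square we have $|1-e^{-2\pi i\alpha Z}|\le6\pi\alpha e^{4\pi\alpha}<c\alpha$, so $Q$ is disjoint from the disc $\D=\{|z|<1\}$. In this coordinate $F$ extends to the sphere, fixes $0$ and $c\alpha$, omits $\infty$ on $\D$, and satisfies
\begin{equation}\label{tangent}
F(z)=e^{2\pi i\alpha}z\,(1+o(1))\qquad(z\to0).
\end{equation}

Let $\psi$ be the quasiconformal homeomorphism of the sphere which has Beltrami coefficient $\nu$ and fixes $0$, $1$ and $\infty$. Its pointwise dilatation $K$ is at most $2$. By compactness of normalized $2$-quasiconformal maps,
$$
\D_{1/C_1}\subset\psi(\D)\subset\D_{C_1}
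$$
for an absolute constant $C_1\ge1$. By Step 1, $\tilde f=\psi\circ F\circ\psi^{-1}$ is holomorphic and injective on $\psi(\D)$.

\medskip
\noindent{\bf Step 3: distortion.} Let $u=\frac1{2\pi}\log\frac1{|z|}$. In the coordinate $Z$,
$$
|\nabla u|=\frac{\alpha}{|e^{2\pi i\alpha Z}-1|}\le\frac{\alpha}{|e^{-2\pi\alpha y}-1|}.
$$
This is at most $1/(2\pi|y|)$ for $y\le-2$, and at most $\alpha+1/(2\pi y)\le1$ for $y\ge2$. Within $\D$, the function $K-1$ is supported in the set $A-1\le x\le A$, $|y|\ge2$. For $y\ge2$ we have $|D\Psi-\mathrm{Id}|\le(1+2\pi)\eta e^{-2\pi y}$, so $K-1\le e^{-2\pi y}$. The following conformally invariant integral is therefore bounded:
\begin{equation}\label{integral}
\int_\D(K-1)|\nabla u|^2\le\int_2^\infty\Big(e^{-2\pi y}+\frac1{4\pi^2y^2}\Big)dy\le1 .
\end{equation}

We draw two consequences. First, $(K-1)/|z|^2$ is integrable near $0$. Under this hypothesis the Teichm\"uller--Wittich--Belinskii theorem states that $\psi(z)/z$ has a finite nonzero limit at $0$. By (\ref{tangent}), $\tilde f'(0)=e^{2\pi i\alpha}$.

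Second, consider the annulus $t<|z|<1$, of modulus $L=\frac1{2\pi}\log\frac1t$. By (\ref{integral}), the Dirichlet integral of $u\circ\psi^{-1}$ on its image under $\psi$ is at most $L+1$. The modulus of this image is thus at least $L^2/(L+1)\ge L-1$. By Gr\"otzsch's theorem it is at most $\frac1{2\pi}\log(4C_1/R)$, where $R=\max_{|z|\le t}|\psi(z)|$. It follows that
\begin{equation}\label{linear}
|\psi(z)|\le4e^{2\pi}C_1|z|\qquad(z\in\D).
\end{equation}

Put $\rho=r_0/C_1$ and $f(z)=\tilde f(\rho z)/\rho$, so that $f\in\mathcal S(\alpha)$. Let $C_2=4e^{2\pi}C_1/\rho$. By (\ref{linear}), a periodic orbit of $F$ in $\{0<|z|\le t\}$ gives a cycle of $f$ in $\overline\D_{C_2t}$ whenever $C_2t<1$. We take $C=2e^\pi c\,C_2$.

\medskip
\noindent{\bf Step 4: cycles.} The covering $\tilde\Pi=\psi\circ\Pi$ satisfies $\tilde\Pi\circ G=\tilde\Pi$ and $\tilde\Pi\circ T=\tilde f\circ\tilde\Pi$. It is holomorphic in the interior of $\Omega$. By continuity across $i\R$, it is then holomorphic near each point whose $G$-orbit avoids the strip $0\le y\le1$.

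In particular $\exp(-2\pi iZ/(A+s))$, for $y<0$, defines through $\tilde\Pi$ a holomorphic coordinate centered at $\psi(c\alpha)$. In this coordinate $\tilde f$ is the multiplication by $\exp(-2\pi i/(A+s))$. This proves (a).

For (b), let $\mathcal O$ be the preimage of the cycle of $g$ under $Z\mapsto e^{2\pi iZ}$. It is a single orbit of the group generated by $G$ and $T$, and on it $y\ge h/2\pi>3$. For $Z_0\in\mathcal O$ we have $G^q(Z_0)=Z_0+p$, where $p$ is an integer and $0<p\le q(A+\eta)\le2q/\alpha$. The stabilizer of $Z_0$ is generated by $G^{-q}\circ T^p$. Thus $\tilde\Pi(\mathcal O)$ is an orbit of $\tilde f$ of period $p$, and its multiplier is $(G^{-q}\circ T^p)'(Z_0)=1/\mu$.

Finally, on $\Pi(\mathcal O)$ we have $y\ge h/2\pi-1$, so $|e^{-2\pi i\alpha Z}|\ge e^{\alpha h-\pi}\ge2$. Hence $|z|\le2e^\pi c\,\alpha e^{-\alpha h}$ there, and (b) follows from Step 3. \qed

\section{\bf Realizing Rotation Numbers}

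Fix an irrational number $\alpha$ satisfying (\ref{brjuno}). Our space of parameters is
$$
\mathcal J=[0,\eta]^{\mathbb N},
$$
with the product of the normalized Lebesgue measures. For $s=(s_n)\in\mathcal J$ put
$$
\theta_n(s)=\frac1{\alpha_n^{-1}+s_n}\in(0,1/2),\qquad\zeta_n(s)=e^{2\pi i\theta_n(s)} .
$$
These numbers are unchanged when $\alpha$ is replaced by $-\alpha$.

\stmt{Lemma 3} There is an infinite set $\mathcal N\subset\mathbb N$ with the following property. For every $s\in\mathcal J$, some $f\in\mathcal S(\alpha)$ has cycles $O_n$, $n\in\mathcal N$, such that $O_n$ has multiplier $\zeta_n(s)^{\pm1}$ and $\max_{z\in O_n}|z|\to0$.

\proof 1) We first choose $\mathcal N$. Let $\ell_j=\log(1/(C\alpha_j))$. Given an integer $k\ge1$, put $h_0=k$ and, as long as $h_j>\ell_j$,
$$
h_{j+1}=(h_j-\ell_j+10)/\alpha_j .
$$
The numbers $h_j$ are positive, and whenever $h_n$ is defined,
\begin{equation}\label{heights}
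k=\beta_nh_n+\sum_{j<n}\beta_j(\ell_j-10).
\end{equation}
By (\ref{brjuno}) the sum tends to $+\infty$ with $n$. The process therefore stops at an index $n=n(k)$, for which $h_n\le\ell_n$. Then (\ref{heights}) bounds $k$ in terms of $n(k)$, so the set $\mathcal N$ of all the indices $n(k)$ is infinite. For each $n\in\mathcal N$ we fix $k_n$ with $n(k_n)=n$. These integers are distinct, so $k_n\to\infty$.

\medskip
2) Given $M$, we define maps $f_j^M\in\mathcal S(\alpha_j)$ for $j=M,\dots,0$, starting with $f^M_M(z)=e^{2\pi i\alpha_M}z$. Since $1/\alpha_j\equiv\pm\alpha_{j+1}$ modulo $1$, either $f^M_{j+1}$ or its conjugate by $z\mapsto\bar z$ belongs to $\mathcal S(1/\alpha_j)$. Lemma 2, applied to this map and to $s_j$, gives $f^M_j$.

Let $n\in\mathcal N$ with $n<M$, and let $h_0,\dots,h_n$ be the sequence which starts at $k_n$. We have $C\alpha_n=e^{-\ell_n}\le e^{-h_n}<1$. By (a), $f^M_n$ has a fixed point in $\{0<|z|\le e^{-h_n}\}$ with multiplier $\zeta_n(s)^{-1}$. For $j<n$,
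$$
\alpha_jh_{j+1}\ge10,\qquad C\alpha_je^{-\alpha_jh_{j+1}}=e^{-h_j-10}<1 .
$$
So (b) gives successively a cycle of $f^M_j$ in $\{|z|\le e^{-h_j}\}$ for each $j<n$. In the end $f_0^M$ has a cycle in $\{|z|\le e^{-k_n}\}$ with multiplier $\zeta_n(s)^{\pm1}$ and period at most $2^n/\beta_n$. These bounds do not depend on $M$.

\medskip
3) By a diagonal argument we pass to a subsequence along which $f_0^M$ converges to some $f\in\mathcal S(\alpha_0)$ and, for each $n\in\mathcal N$, the points of the $n$-th cycle converge while its period $p$ and its multiplier are eventually constant. The limit points are simple fixed points of the $p$-th iterate of $f$, because $\zeta_n(s)\ne1$. So is the origin, because $\alpha_0$ is irrational. By Hurwitz's theorem, the $p$ points of the cycle and the origin have $p+1$ distinct limits. This gives $O_n$. If $\alpha\equiv-\alpha_0$ modulo $1$, we conjugate $f$ by $z\mapsto\bar z$. \qed

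\vspace{0.2in}
To pass from maps to foliations we use the realization theorem of P\'erez-Marco and Yoccoz (\cite{PY}): {\it if $\alpha>0$ is irrational and $f(z)=e^{-2\pi i\alpha}z+\cdots$ is a holomorphic germ, there is a germ of holomorphic vector field
\begin{equation}\label{saddle}
V=x\,\partial_x-\alpha y\,(1+b(x,y))\,\partial_y,\qquad b(0,0)=0,
\end{equation}
whose holonomy along the separatrix $y=0$ is holomorphically conjugate to $f$.}

Assume from now on that $\alpha>0$. For $s\in\mathcal J$, let $V_s$ be a vector field (\ref{saddle}) which realizes the map $f$ given by Lemma 3 for $-\alpha$ and $s$.

\stmt{Lemma 4} For almost every $s\in\mathcal J$ and every neighborhood $U$ of the origin, $\zeta_n(s)\in\Rot(V_s,U)$ for all large $n\in\mathcal N$.

\proof For almost every $s$, all the numbers $\theta_n(s)$ are Diophantine. By Siegel's theorem (\cite{S}), the first return map of $f$ at a point of $O_n$ is then conjugate to the multiplication by $\zeta_n(s)^{\pm1}$.

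Choose a small $r>0$ such that the circle $\Gamma=\{|x|=r,\ y=0\}$ lies in $U$. Its holonomy $f_r$, on the transversal $x=r$, is conjugate to $f$ near $0$. For large $n\in\mathcal N$, the cycle $O_n$ therefore gives a cycle of $f_r$ so close to $0$ that the lifts of $\Gamma$ through its points stay in $U$. These lifts join to form a loop in a leaf, whose holonomy is the first return map. \qed

\section{\bf Adapting Calsamiglia--Sad}

We now show that algebraic germs account only for a negligible part of $\mathcal J$. This is the dimension argument of \cite{GT} and \cite[Section 4]{CaS}. We use measure in place of Baire category, since Lemma 4 asks for Diophantine numbers.

An {\it analytic family with $l$ parameters} is a regular real analytic foliation of an open set $W\subset\R^l\times\R^d$ whose leaves are contained in the slices $\{t\}\times\R^d$, with codimension $m\ge2$ in them. Its {\it members} are the foliations $\mathcal G_t$ induced on the slices. We allow $l=0$.

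We use the following properties of globally subanalytic sets (\cite{DM}). They include the semialgebraic sets and the graphs of analytic maps restricted to compact semialgebraic sets. They are stable under products, Boolean operations and projections. Projections do not increase their dimension, and preserve it when the fibers are finite. Finally, those which are countable are finite.

\stmt{Lemma 5} Consider an analytic family with $l$ parameters, and let $k>l$. Then $\bigcup_t\Rot(\mathcal G_t)^k$ has measure zero in $(S^1)^k$.

\proof 1) Let $\gamma_0$ be a loop in a leaf. Through its base point take a small transversal $B\times\Sigma$, where $B$ is a closed ball of parameters and $\Sigma$ is a closed ball in an affine $m$-plane. A chain of flow boxes along $\gamma_0$ defines a holonomy map
$$
(t,a)\mapsto(t,P_t(a)),
$$
analytic in a neighborhood of $B\times\Sigma$. Any loop in a leaf which is uniformly close to $\gamma_0$ follows the same chain. Its holonomy, in the member $\mathcal G_t$ that contains it, is thus the germ of $P_t$ at a fixed point interior to $\Sigma$.

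The loops in the leaves form a separable metric space for the uniform distance. Hence countably many maps $P$ of this kind account for all of them.

\medskip
2) For each of these maps, let $E_P\subset B\times S^1$ be the set of pairs $(t,\zeta)$ with the following property: there is an open ball $\Delta\subset\Sigma$ which meets $\Fix(P_t)$, and $DP_t$ has an eigenvalue in $\R_{>0}\,\zeta$ at every point of $\Delta\cap\Fix(P_t)$. This is a first order condition on $P$ and its derivative, so $E_P$ is globally subanalytic.

After shrinking $\Delta$ we may take its center and radius rational. For a fixed $t$, each such ball accounts for at most $m$ values of $\zeta$. The fibers of $E_P$ over $B$ are therefore countable, and so finite. By Lemma 1, if $\zeta\in\Rot(\mathcal G_t)$ then $(t,\zeta)\in E_P$ for some $P$.

\medskip
3) Choose $k$ of the sets $E_P$, say $E_1,\dots,E_k$, with repetitions allowed. The set
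$$
\{(t,\zeta_1,\dots,\zeta_k):\ (t,\zeta_i)\in E_i\ \text{ for }1\le i\le k\}
$$
is globally subanalytic and has finite fibers over $\R^l$. Its projection to $(S^1)^k$ has dimension at most $l<k$, and so has measure zero. Countably many such projections cover the set in the statement. \qed

\stmt{Lemma 6} Let countably many analytic families be given. For almost every $s\in\mathcal J$ the following holds: for each member $\mathcal G$ of each family, $\zeta_n(s)\in\Rot(\mathcal G)$ for only finitely many $n$.

\proof Take one of the families, with $l$ parameters, and distinct indices $n_0,\dots,n_l$. The number $\zeta_n(s)$ depends only on $s_n$, through a diffeomorphism onto an arc. By Lemma 5, the $s$ for which $\zeta_{n_0}(s),\dots,\zeta_{n_l}(s)$ all belong to a single set $\Rot(\mathcal G_t)$ form a null set. There are only countably many choices of the family and of the indices. \qed

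\stmt{Lemma 7} The foliations defined near the origin by the algebraic germs of vector fields in $(\C^2,0)$, or in $(\R^d,0)$ with $d\ge3$, are members of countably many analytic families.

\proof Let $X$ denote the coordinates. We use the description of algebraic series by the implicit function theorem (\cite{AM}; equivalently, they form the henselization of the polynomial ring localized at the origin). It says that finitely many algebraic series vanishing at $0$ are among the components of the solution $w(X)$, $w(0)=0$, of a polynomial system
$$
\Phi(X,w)=0,\qquad\Phi(0,0)=0,\qquad\det\partial_w\Phi(0,0)\ne0 .
$$
Fix the number of equations, a bound for their degrees, and the components which make up the vector field. The coefficients $t$ of $\Phi$ then range over an open subset of a finite dimensional space. The solution is analytic in $(t,X)$ on a product neighborhood of each point $(t_0,0)$, and countably many such neighborhoods cover all these points. Removing from each of them the zeros of the vector field, we obtain the families. \qed

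\vspace{0.2in}
\noindent{\bf Proof of Theorem 1.} Choose $s$ satisfying Lemma 4, and also Lemma 6 for the families of Lemma 7. Suppose that $V_s$ is topologically equivalent to an algebraic germ $V'$, by a homeomorphism $U\to U'$. After shrinking the neighborhoods, the foliation of $V'$ on $U'$ is a restriction of a member $\mathcal G$ of one of the families. Then
$$
\Rot(V_s,U)=\Rot(V',U')\subset\Rot(\mathcal G).
$$
The first set contains $\zeta_n(s)$ for infinitely many $n$, and the last for only finitely many. This is a contradiction.

Suppose now that the examples fell into countably many topological classes. We add one representative of each class to our list, as a family with no parameters. The same argument then gives an example lying in none of these classes. \qed

\vspace{0.2in}
\noindent{\bf Proof of Theorem 2.} If $\lambda$ is a negative irrational non-Brjuno number, Theorem 1 with $\alpha=-\lambda$ gives germs with no topological polynomial model, and hence with no holomorphic one. If $\lambda$ is a negative Brjuno number, every germ is holomorphically linearizable (\cite{B}). If $\lambda$ is negative and rational, every germ is topologically equivalent to its linear part or to a polynomial resonant normal form (\cite{CS}). The other values of $\lambda$ are covered by the Poincar\'e--Dulac theorem. \qed

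\section{\bf Real Case}

To prove Theorem 3 we follow $V_s$ in imaginary time. Let $J$ be the block diagonal matrix of size $d-4$ with blocks $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, completed by one zero entry if $d$ is odd. Then $e^{2\pi J}$ is the identity. With the notation (\ref{saddle}) for $V_s$, consider on $\C^2\times\R^{d-4}=\R^d$ the real analytic vector field $Y_s$ given by
$$
\dot x=ix,\qquad\dot y=-i\alpha y\,(1+b(x,y)),\qquad\dot w=Jw .
$$
Its linear part is invertible when $d$ is even.

Choose $s$ such that all the $\theta_n(s)$ are Diophantine and Lemma 6 holds for the families of algebraic germs in $(\R^d,0)$. Let $U$ be a neighborhood of the origin. For small $r>0$ it contains the closed orbit $\{|x|=r,\ y=0,\ w=0\}$. Near this orbit, the return map to the section $x\in\R_{>0}$ is
$$
(x,y,w)\mapsto(x,f_x(y),w),
$$
where $f_x$ is the holonomy of $V_s$ on the transversal through $(x,0)$.

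The flows of $V_s$ in real time and in imaginary time commute. So the flow in real time $\tau$ conjugates $f_r$ to $f_{e^\tau r}$, analytically in $\tau$. Near $(r,0,0)$ the return map is thus conjugate to
$$
(\tau,y,w)\mapsto(\tau,f_r(y),w).
$$
As in Lemma 4, for large $n\in\mathcal N$ the cycle $O_n$ gives a closed orbit of $Y_s$ in $U$. By Siegel's theorem its holonomy is conjugate to $R_{\zeta_n(s)}$ on $\R^{d-3}\times\C$.

Hence $\Rot(Y_s,U)$ contains $\zeta_n(s)$ for infinitely many $n$, whatever the neighborhood $U$. By the choice of $s$, no algebraic germ has this property. Since the property is preserved by topological equivalence, Theorem 3 follows. \qed

\end{document}
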